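# A completeness theorem for quantum gate sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aaronson, Grier and Schaeffer asked whether the known examples exhaust the ways in which a set of qubit gates can fail to be universal, and whether there are undiscovered discrete gate sets analogous to the stabilizer gates. We answer both questions. A set of qubit gates of arbitrary arities is encoded universal unless, in some common one-qubit basis, its gates are all monomial, all non-entangling, or all Clifford. In every local dimension, we determine the gate sets that are not universal with ancillas, and we show that every other finite gate set with algebraic entries computes BQP on computational-basis inputs. The proof adapts the strategy of Guralnick and Tiep's proof of Larsen's conjecture.

## 1. Introduction

With constants available, a set of Boolean gates is universal unless its gates are all monotone or all affine. Aaronson, Grier and Schaeffer [1, §1] asked for the quantum analogue of this theorem of Post. They listed the basis-preserving gates, the one-qubit gates and the conjugated stabilizer gates, and asked whether this list "basically exhausts the ways in which quantum gates on qubits can fail to be universal". They noted that the classification was open even for one- and two-qubit gates.

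### 1.1 Setting

Let $V=\mathbb C^d$ with $d\ge2$, let $\mathcal A=\operatorname{End}(V)$, and let $\mathcal A_n=\mathcal A^{\otimes n}$. The tensor factors are called *sites*, and we identify $x$ with $x\otimes1$. Write $t_{ij}$ for the swap of sites $i$ and $j$, and $t=t_{12}$.

A *gate set* $\Gamma$ is any set of unitaries in $\bigcup_k\mathcal A_k$. As in [1], wires may be permuted freely. Let $G_n\le \mathrm U(V^{\otimes n})$ be the closed group generated by the scalars, the site permutations $S_n$, and the gates of arity at most $n$. Put $G=\bigcup_nG_n$ and $g\cdot x=gxg^{-1}$.

Call $\Gamma$ **exceptional** if one of the following holds.

* **(I) Local subalgebra.** There is a $*$-algebra $\mathcal B$ with $\mathbb C1\subsetneq\mathcal B\subsetneq\mathcal A$ such that every $k$-site gate normalizes $\mathcal B^{\otimes k}$.
* **(II) Non-entangling.** There is a unitary factorization $V=V_1\otimes\dots\otimes V_m$, with $m\ge1$ and all $\dim V_i\ge2$, such that every $k$-site gate permutes the $mk$ factor algebras $\operatorname{End}(V_i)$ by conjugation.
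* **(III) Clifford.** There is a unitary identification $V=(\mathbb C^p)^{\otimes m}$, with $p$ prime, such that every $k$-site gate normalizes $\mathcal P^{\otimes k}$. Here $\mathcal P$ is the Pauli group of $V$, including all phases.

For qubits, (I) says that all gates are monomial in a common one-qubit orthonormal basis. Condition (II) says that all gates are products of one-qubit gates and swaps. Condition (III) says that all gates are Clifford in a common one-qubit basis.

We say that $\Gamma$ *implements* a unitary $u\in\mathcal A_n$ *with ancillas* if for every $\varepsilon>0$ there are $k$, a unit vector $\Psi\in V^{\otimes k}$ and $g\in G_{n+k}$ such that
$$\|g(\xi\otimes\Psi)-u\xi\otimes\Psi\|\le\varepsilon\quad\text{for all unit vectors }\xi. \tag{1}$$
Thus the ancillas must be returned, up to the error $\varepsilon$.

We call $\Gamma$ *encoded universal* if there is a two-dimensional subspace $C\subset V^{\otimes m}$ such that, for all $n$, every unitary of $C^{\otimes n}$ is the restriction of an element of $G_{mn}$.

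Fix a finite set $\Theta\subset V$ of unit vectors whose projectors span $\mathcal A$. For qubits one may take $|0\rangle,|1\rangle,|+\rangle,|{+i}\rangle$.

### 1.2 Results

**Theorem A.** *If every $G_n$ is finite modulo scalars, then $\Gamma$ is exceptional.*

**Theorem B.** *The following are equivalent.*

* (a) *$\Gamma$ is not exceptional.*
* (b) *$\Gamma$ implements every unitary with ancillas.*
* (c) *$\Gamma$ implements every unitary with ancillas that are tensor products of members of $\Theta$.*
* (d) *There is one fixed ancilla state $\Psi$ such that, for each real $\theta$, some $g\in G$ satisfies $g(\xi\otimes\Psi)=e^{i\theta t}\xi\otimes\Psi$ for all $\xi\in V^{\otimes2}$.*

*These conditions imply that $\Gamma$ is encoded universal. For $d=2$ they are equivalent to encoded universality.*

**Theorem C.** *Let $\Gamma$ be finite and non-exceptional, with algebraic entries. Given a Clifford+$T$ circuit with a basis input, and $\varepsilon>0$, one can construct a $\Gamma$-circuit with a computational-basis input that simulates it: measuring designated sites in the computational basis reproduces its output distribution within $\varepsilon$ in total variation. The construction takes time polynomial in the circuit size and $1/\varepsilon$. In particular, $\Gamma$-circuits compute all of BQP.*

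We do not list the subclasses of the exceptional families. Nor do we claim that exceptional circuits are classically simulable for every choice of input and measurement basis.

### 1.3 Previous work

Earlier structural criteria assume that particular gates are present: all one-qudit gates [3, 4], CNOT [21], or the Clifford group [17]. Classifications are known within restricted families: classical reversible gates [1], Clifford gates [7], two-qubit Hamiltonians acting on two qubits [6], and commuting two-qubit Hamiltonians [2].

The exchange interaction is encoded universal [11]. Computational universality of fixed exchange pulses was proved in 2026 [5, 15].

For general gate sets, the strongest results I know of are the following.

* Ivanyos [9] used the Guralnick–Tiep theorem to show that ancilla-free universality on some number of sites is decidable. Karamchedu, Fox and Gottesman [10] improved his bound. These tests do not describe the gate sets that fail them, and many encoded universal sets do fail them. The discrete case was understood under the additional assumption that the groups are unitary 2-designs; see [8] and the result of Heinrich quoted in [10].
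* Liu and Meng [15] proved an FP versus #P-hard dichotomy for exact amplitudes over any finite qubit gate set. This does not decide universality. As they note, the hard side contains gate sets that generate finite abelian groups.

Theorems A and B need no assumption on arity, irreducibility, symmetry or available one-site gates. To my knowledge, Theorems A–C are new even for arbitrary sets of two-qubit gates.

### 1.4 Method

Guralnick and Tiep [8] study a linear group through its conjugation action on $\operatorname{End}(W)$. If the group is infinite, its Lie algebra is an invariant subspace; this is Larsen's alternative. If it is finite, they reduce to groups of symplectic type and nearly simple groups. They then compare the small index of the normalizer of a 3-cycle or long root subgroup with lower bounds on representation degrees.

Their theorem does not apply to our groups, which may be reducible and have large moments. Their idea does: it shows that every nonabelian finite irreducible group has a nontrivial orbit on $\operatorname{End}(W)$ of size polynomial in $\dim W$. For $G_n$ this size is $2^{O(n)}$, far less than $n!$, so the operators in the orbit are highly symmetric. Following an idea of Ivanyos [9], we express conditions on symmetric tensors by polynomial ideals. This forces an exceptional structure.

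In the infinite case we show that compressions of the Lie algebra give all operators. The classification of finite simple groups enters only through Lemma 3.

## 2. Recognizing exceptional gate sets

Write $y^{(j)}$ for $y\in\mathcal A$ placed at site $j$. An operator is a *product* if it is an elementary tensor. It is *1-local* if it is a sum of one-site operators.

Let $\pi_i$ be the projection of $\mathcal A=\mathbb C1\oplus\mathfrak{sl}_d$ onto $\mathfrak{sl}_d$, applied at site $i$. Then $x$ is 1-local if and only if $\pi_i\pi_{i'}x=0$ for all $i\ne i'$.

**Lemma 1.** *If some non-scalar operator has a $G$-orbit consisting of 1-local operators, then $\Gamma$ is exceptional.*

*Proof.* Let $\mathfrak l$ be the set of $y\in\mathcal A$ for which the orbit of $y^{(1)}$ is 1-local. This is a $*$-closed Lie algebra containing the scalars.

If $\sum_jy_j^{(j)}$ has a 1-local orbit, then each $y_j$ lies in $\mathfrak l$. To see this, apply elements of $G$ to site $j$ together with unused sites. Hence $\mathfrak l\ne\mathbb C1$, and $\mathfrak l_k=\sum_{j\le k}\mathfrak l^{(j)}$ is $G_k$-invariant.

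Let $\mathcal B$ be the algebra generated by $\mathfrak l$. Then $\mathfrak l_k$ generates $\mathcal B^{\otimes k}$, so (I) holds unless $\mathcal B=\mathcal A$.

If $\mathcal B=\mathcal A$, then $\mathfrak l$ is irreducible. So $\mathfrak l=\mathbb C1\oplus\mathfrak s_1\oplus\dots\oplus\mathfrak s_m$ with $*$-closed simple ideals $\mathfrak s_i$, and $V=\bigotimes V_i$ with $\mathfrak s_i$ generating $\operatorname{End}(V_i)$. Each gate permutes the simple ideals of $\mathfrak l_k$, which gives (II). ∎

**Lemma 2.** *Let $w=z_1\otimes\dots\otimes z_b\neq0$, where the $z_i\in\mathcal A$ are not all proportional and their ranges span $V$. Suppose that $g\cdot w^{\otimes k}$ is a product for all $k$ and all $g\in G_{bk}$. Then $\Gamma$ is exceptional.*

*Proof.* Let $\Sigma_0\subset\mathbb P(\mathcal A)$ be the set of factors of all these products. Every word in $\Sigma_0$ occurs as a tensor factor of some $g\cdot w^{\otimes k}$: use a separate block of sites for each letter, then permute sites.

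It follows that $G_k$ preserves the Segre image of $\Sigma_0^k$ in $\mathbb P(\mathcal A_k)$. It therefore preserves the image of $\Sigma^k$, where $\Sigma$ is the Zariski closure of $\Sigma_0$.

Let $\mu$ be the sum of the Fubini–Study volume measures of the irreducible components of $\Sigma$, with unit mass on isolated points. This is a finite measure of full support. The Segre embedding is isometric, and $G_k$ acts unitarily on $\mathcal A_k$ and permutes the components of $\Sigma^k$. Hence $G_k$ preserves $\mu^{\otimes k}$.

Put $\sigma(z)=zz^*/\operatorname{tr}(zz^*)$. This map is equivariant and respects tensor products. Call $z,z'\in\Sigma$ *adjacent* if $\operatorname{tr}(\sigma(z)\sigma(z'))>0$.

*Case 1: the adjacency graph is disconnected.* Let $V_i$ be the sum of the ranges of the members of its $i$-th connected component. The $V_i$ are mutually orthogonal and span $V$.

Every vertex has a loop, so the connected components of the corresponding graph on $\Sigma^k$ are the products of components. Thus $G_k$ permutes the spaces $V_{i_1}\otimes\dots\otimes V_{i_k}$. This gives (I), with $\mathcal B$ spanned by the projections onto the $V_i$.

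*Case 2: the graph is connected and $\sigma$ is not constant on $\Sigma$.* Define $\Phi:L^2(\mu)\to\mathcal A$ by $\Phi f=\int f\sigma\,d\mu$, and let $T=\Phi\Phi^*$. Then $T\ge0$ has rank at least two, and $T^{\otimes k}$ commutes with $G_k$.

The operator $\Phi^*\Phi$ has the continuous nonnegative kernel $\operatorname{tr}(\sigma(z)\sigma(z'))$. If $f$ is a real eigenfunction for its top eigenvalue, the variational principle puts $|f|$, and hence $f_+$ and $f_-$, in the same eigenspace. A nonnegative function in this eigenspace that is positive at a point is positive at all adjacent points, and hence everywhere. So the top eigenvalue $\lambda_1$ is simple and has a strictly positive eigenfunction $f$. The top eigenvector $\rho=\Phi f$ of $T$ is then positive definite.

Let $F$ be the eigenspace of $T$ for the next eigenvalue $\lambda_2>0$. The group $G_k$ preserves the eigenspaces of $T^{\otimes k}$ for $\lambda_1^k$ and $\lambda_1^{k-1}\lambda_2$, namely
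$$\mathbb C\rho^{\otimes k}\qquad\text{and}\qquad\sum_j\rho^{\otimes(j-1)}\otimes F\otimes\rho^{\otimes(k-j)}.$$
Multiplying by $(\rho^{\otimes k})^{-1}$ shows that it preserves $\sum_j(\rho^{-1}F)^{(j)}$. Lemma 1 applies.

*Case 3: $\sigma$ is constant on $\Sigma$.* Since the ranges span $V$, every member of $\Sigma$ is invertible. Choose distinct members $z,z'$, scaled so that $zz^*=z'z'^*$. Then $u=z^{-1}z'$ is a non-scalar unitary. The identity
$$u^{(1)}=(z^{\otimes k})^{-1}(z'\otimes z^{\otimes(k-1)})$$
shows that the orbit of $u^{(1)}$ consists of products.

Let $P\le\mathrm U(V)$ be the closed group of all unitaries with this property, and let $\bar P=P/\mathrm U(1)\ne1$. If a product of unitaries has an orbit consisting of products, then each factor lies in $P$, again by using unused sites. Hence $G_k$ normalizes $P^{\otimes k}$ and acts by automorphisms on $\bar P^k$.

If $\bar P$ is infinite, apply Lemma 1 to the Lie algebra of $P$.

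Suppose that $\bar P$ is finite and has a nonabelian simple subnormal subgroup. Every such subgroup of $\bar P^k$ lies in one direct factor, because it centralizes each factor that does not contain it. So some non-scalar one-site operator has only one-site conjugates, and Lemma 1 applies.

Otherwise $O_p(\bar P)\ne1$ for some prime $p$. Let $Q\le P$ be the preimage of $\Omega_1(Z(O_p(\bar P)))$. This construction is characteristic and commutes with direct products, so $G_k$ normalizes $Q^{\otimes k}$.

If $Q$ does not span $\mathcal A$, its span gives (I). If it does, Schur's lemma shows that the commutator form on the elementary abelian group $Q/\mathrm U(1)$ is nondegenerate. By the finite Stone–von Neumann theorem, $Q$ is then a Pauli group in a suitable orthonormal basis. This is (III). ∎

## 3. Two lemmas on finite groups

The first lemma is the form in which we use the argument of [8]. A related statement about permutation representations was proved by Nikolov and Pyber [18].

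**Lemma 3.** *There is an absolute constant $c$ with the following property. Let $H\le\mathrm U(W)$ be irreducible, contain the scalars, and be finite modulo scalars. Let $X$ be the set of operators on $W$ having at most $(\dim W)^c$ conjugates under $H$. Then the centralizer of $X$ in $H$ is abelian.*

*Proof.* All implied constants are absolute.

*Simple groups.* A nonabelian finite simple group $T\le\mathrm{PGL}_e(\mathbb C)$ has a nonidentity element whose $\operatorname{Aut}(T)$-orbit has size $e^{O(1)}$. To prove this we may ignore finitely many $T$, since $e\ge2$.

If $T=\mathrm{Alt}(m)$ with $m\ge9$, then $e\ge m-2$ [12, §5.3], and a 3-cycle works.

If $T$ is of Lie type, of untwisted rank $r$ over $\mathbb F_q$, the Landazuri–Seitz bounds [12, §5.3] give $q^r\le e^{O(1)}$. For $r\le8$ we have $|T|\le q^{O(1)}$. For $r>8$ the group is classical, and its long root elements form an $\operatorname{Aut}(T)$-invariant set. They are represented by matrices $1+y$ of size at most $2r+1$ over $\mathbb F_{q^2}$, with $\operatorname{rank}y\le2$. There are at most $q^{O(r)}$ such matrices.

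*Primitive groups.* Let $K\le\mathrm{SL}_e(\mathbb C)$ be finite and primitive, with $e\ge2$. Its abelian normal subgroups lie in its scalar subgroup $Z$, and $|Z|\le e$. We claim that the generalized Fitting subgroup $F^*(K)$ is generated by conjugacy classes of size $e^{O(1)}$.

The Fitting subgroup $F$ has class at most two. Otherwise the last but one nontrivial term of its lower central series would be abelian, normal and non-central. Representatives of the cosets of $Z=Z(F)$ in $F$ are therefore eigenvectors for conjugation by $F$, with distinct characters. They are linearly independent, so $|F|\le e^3$.

Choose a non-central element in each component of $K$. These elements are linearly independent, because distinct components commute. So there are at most $e^2$ components, and their centres lie in $Z$. By the result on simple groups, each component contains a non-central element with $e^{O(1)}$ conjugates in $K$. This proves the claim.

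Note also that $C_K(F^*(K))=Z(F^*(K))=Z$.

*The general case.* Choose a system of imprimitivity $W=W_1\oplus\dots\oplus W_s$ with $s$ maximal, and put $e=\dim W_1$. The stabilizer of $W_1$ acts on it as $\mathrm U(1)K$, with $K\le\mathrm{SL}(W_1)$ finite and primitive.

Take the identity of $W_1$ and, if $e\ge2$, the generators of $F^*(K)$ found above. Extend them by zero on the other $W_i$. Each has at most $s\,e^{O(1)}$ conjugates under $H$. An element of $H$ commuting with all these conjugates preserves each $W_i$ and is scalar on it. Such elements commute with each other. ∎

**Lemma 4.** *A subgroup $H\le S_\ell$ of index at most $A^\ell$ contains the alternating group on a set of at least $\ell/(6A^3)$ points.*

*Proof.* The 3-cycles in $H$ generate $\prod_{i=1}^s\mathrm{Alt}(B_i)$, where the $B_i$ are the orbits of the group they generate, including singletons. Let $T$ contain one point from each $B_i$. Then $H_0=H\cap\mathrm{Sym}(T)$ contains no 3-cycle.

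We use Bochert's classical argument. Let $\Delta\subset T$ be a smallest base for $H_0$, and suppose $|\Delta|>s/2$. Then $T\setminus\Delta$ is not a base, so some $g\neq1$ in $H_0$ is supported in $\Delta$. Let $g$ move $\alpha$. Some $h\ne1$ in $H_0$ fixes $\Delta\setminus\{\alpha\}$ pointwise, and it must move $\alpha$. The supports of $g$ and $h$ meet only in $\alpha$, so $[g,h]$ is a 3-cycle. This is a contradiction.

Thus $|\Delta|\le s/2$. Since $H\cap\mathrm{Sym}(T\setminus\Delta)=1$, we get $\lceil s/2\rceil!\le A^\ell$, and hence $s!\le(2A^2)^\ell$. The group $H$ permutes the $B_i$. With $m=\max|B_i|$, this gives
$$(\ell/3A)^\ell\le|H|\le s!\prod_i|B_i|!\le(2A^2m)^\ell.\qquad∎$$

## 4. Proof of Theorem A

Suppose that every $G_n$ is finite modulo scalars and that $\Gamma$ is not exceptional. Let $n$ be large.

### 4.1 A small orbit

The commutant of $S_n$ on $V^{\otimes n}$ is $\operatorname{Sym}^n\mathcal A$. So $V^{\otimes n}$ has at most $\nu=(n+1)^{d^2}$ irreducible $S_n$-summands, counted with multiplicity. It therefore has an irreducible $G_n$-submodule $W$ with
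$$\dim W\ge d^n/\nu. \tag{2}$$

Since $\dim W>\nu$, the image of $S_n$ on $W$ is nonabelian. Lemma 3 gives a $G_n$-orbit $\Omega\subset\operatorname{End}(W)\subset\mathcal A_n$ that is not fixed pointwise by $S_n$ and satisfies
$$|\Omega|\le d^{cn}.$$
Let $E$ be the span of $\Omega$.

For a set $D$ of $d$ sites, let $Q_D:\mathcal A_n\to\mathcal A_n$ be left multiplication by the antisymmetrizer on $D$. Let $R_{ij}x=x-t_{ij}\cdot x$.

For $dq+2\ell\le n$, say that $(q,\ell)$ **vanishes** if a product of $q$ maps $Q_D$ and $\ell$ maps $R_{ij}$, on pairwise disjoint sets of sites, annihilates $E$. The choice of sites does not matter, since $E$ is $S_n$-invariant.

We prove three claims.

1. *For large $n$, if $q\le n/(2d)$ then $(q,1)$ does not vanish.*
2. *There is $r\ge1$, independent of $n$, such that if $\ell\ge1$, $d(q+r)+2\ell\le n$ and $(q,\ell+1)$ vanishes, then $(q+r,\ell)$ vanishes.*
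3. *For fixed $0<\delta\le1/(d+2)$ and large $n$, the pair $(\ell,\ell)$ with $\ell=\lfloor\delta n\rfloor$ vanishes.*

Take $\delta=1/(2d(r+1))$. By Claim 3 and repeated use of Claim 2, the pair $(\ell+r(\ell-1),1)$ vanishes. This contradicts Claim 1 and proves the theorem.

### 4.2 Proof of Claim 1

Suppose that $(q,1)$ vanishes. Let $J\subset V^{\otimes n}$ be the common kernel of all products of $q+2$ antisymmetrizers on disjoint $d$-sets. At most two of these sets meet a given pair $\{i,j\}$. Hence
$$\operatorname{range}(R_{ij}y)\subset J\qquad\text{for all }y\in E\text{ and }i\ne j. \tag{3}$$

The space $J$ is an $S_n$-module. If it contains the Specht module $S^\lambda$, then $\lambda$ has at most $d$ rows and $\lambda_d<q+2$, because the column antisymmetrizer is nonzero on $S^\lambda$. For large $n$ this gives $\lambda_d/n\le2/(3d)$. The entropy bound for multinomial coefficients now yields
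$$\dim S^\lambda\le \frac{n!}{\prod_i\lambda_i!}\le d^{\eta n}$$
for some $\eta<1$ depending only on $d$. Thus $\dim J\le\nu d^{\eta n}$.

Choose $x\in\Omega$ and $i,j$ with $y=R_{ij}x\ne0$. Every $y'\in G_n\cdot y$ lies in $E$ and has rank at most $\dim J$. By (3), $\operatorname{range}(y')+J$ is $S_n$-invariant, and its dimension is at most $2\dim J$.

The ranges of these $y'$ span $W$, by irreducibility. So every irreducible $S_n$-constituent of $W$ has dimension at most $2\dim J$. Hence $\dim W\le2\nu^2d^{\eta n}$, contradicting (2). ∎

### 4.3 Contraction with polynomials

Let $y\in Y_0\otimes\operatorname{Sym}^m(Y)\otimes Y'$, where all spaces are finite-dimensional. Consider a polynomial $f(a,z)$ on $Y_0\times Y$ that is linear in $a$ and homogeneous of degree $k$ in $z$. It is the same thing as a linear form on $Y_0\otimes\operatorname{Sym}^kY$.

If $k\le m$, we can contract $f$ with $y$, and we say that $f$ *kills* $y$ if the result is zero. If $k>m$, we say that $f$ kills $y$ by convention. Two facts follow directly.

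* The polynomials that kill $y$ span a graded $\mathbb C[Y]$-module.
* For $k\le m$, a linear map $F$ on $Y_0\otimes Y^{\otimes k}$ annihilates $y$ if and only if all coordinates of $F(a\otimes z^{\otimes k})$ kill $y$.

### 4.4 Proof of Claim 2

Consider the following equations in $a\in\bigwedge^2\mathcal A\subset\mathcal A_2$ and $z\in\mathcal A$:
$$a\otimes R_{ij}(g\cdot z^{\otimes k})=0\qquad(g\in G_k), \tag{4}$$
$$R_{ij}R_{i'j'}\big(g\cdot(a\otimes z^{\otimes k})\big)=0\qquad(g\in G_{k+2}). \tag{5}$$
They are imposed for all $k$ and all choices of distinct indices.

*There is no solution with $a\ne0$ and $z$ invertible.* Suppose there were. Applying (4) to $g\otimes1$ shows that $(g\cdot z^{\otimes k})\otimes z$ is symmetric. So $g\cdot z^{\otimes k}$ is proportional to $z^{\otimes k}$.

Put $a'=(z\otimes z)^{-1}a$. It is nonzero and antisymmetric, hence not scalar. Multiplying (5) by $(z^{-1})^{\otimes(k+2)}$ shows that $R_{ij}R_{i'j'}v=0$ for every $v\in G\cdot a'$. Taking $j,j'$ to be unused sites gives
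$$\pi_i\pi_{i'}v=\pi_i\pi_{i'}R_{ij}R_{i'j'}v=0.$$
So the orbit of $a'$ is 1-local. By Lemma 1, $\Gamma$ is exceptional, contrary to assumption.

Now take the $\mathbb C[\mathcal A]$-module of polynomials linear in $a$, and factor out the submodule generated by the coordinates of (4) and (5). The quotient is finitely generated. Its fibre at $z$ is dual to the space of solutions $a$, so it is zero when $\det z\ne0$. By Nakayama's lemma and the Nullstellensatz, the quotient is annihilated by $(\det z)^r$ for some $r\geq1$. This $r$ depends only on $\Gamma$.

Assume that $(q,\ell+1)$ vanishes. Let $y$ be obtained from an element of $E$ by applying $q$ maps $Q_D$ and $\ell$ maps $R_{ij}$ on disjoint sets, one of them $R_{12}$. Let $B$ be the set of remaining sites, so $|B|\ge rd$. Maps on disjoint sites commute and $E$ is invariant. The assumption therefore gives:

* $R_{ij}(g\cdot y)=0$ whenever $g\in G_{|B|}$ acts on $B$ and $i,j\in B$;
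* $R_{ij}R_{i'j'}(g\cdot y)=0$ whenever $g\in G_{|B|+2}$ acts on $B\cup\{1,2\}$ and the four indices are distinct elements of that set.

In particular, $y$ is symmetric on $B$, and it is antisymmetric on $\{1,2\}$. By §4.3, all coordinates of (4) and (5) kill $y$. Hence so do all coordinates of $(\det z)^ra$.

The antisymmetrizer $\Lambda$ on $V^{\otimes d}$ satisfies $\Lambda z^{\otimes d}=(\det z)\Lambda$. By §4.3 again, $r$ further maps $Q_D$, on disjoint subsets of $B$, annihilate $y$. Thus $(q+r,\ell)$ vanishes. ∎

### 4.5 Proof of Claim 3

Put $b=d+2$ and $Y=\mathcal A_b$, and let $L=Q_{\{1,\dots,d\}}R_{d+1,d+2}$ act on $Y$. For $g\in G_{bk}$ and $j\le bk$, define a homogeneous polynomial map on $Y$ by
$$F_{g,j}(w)=R_{j,\,bk+j}\big((g\cdot w^{\otimes k})\otimes(g\cdot w^{\otimes k})\big).$$
Its coordinates are the $2\times2$ minors of $g\cdot w^{\otimes k}$ across the cut that separates site $j$ from the rest.

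At a common zero $w$ of these maps, every $g\cdot w^{\otimes k}$ is therefore a product. In particular $w=z_1\otimes\dots\otimes z_b$. If $Lw\ne0$, then the ranges of $z_1,\dots,z_d$ span $V$, and $z_{d+1},z_{d+2}$ are not proportional. Lemma 2 excludes this. So $L$ vanishes at every common zero.

By the Nullstellensatz, there is $r'$ such that all products of $r'$ coordinates of $L$ lie in the ideal generated by the coordinates of finitely many $F_{g,j}$. These data do not depend on $n$.

Suppose that $(\ell,\ell)$ does not vanish. Then there are $x\in\Omega$ and $\ell$ disjoint blocks of $b$ sites with $L^{\otimes\ell}x\ne0$. Let $S_\ell$ permute the blocks. The stabilizer of $x$ has index at most $d^{cn}$. By Lemma 4, it contains the alternating group on $m\ge\delta'n$ blocks, where $\delta'>0$ is independent of $n$. For large $n$ we have $\bigwedge^mY=0$, so $x$ is symmetric in these $m$ blocks.

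We show that the coordinates of each of the finitely many $F_{g,j}$ kill $x$. From the $m$ blocks, form $s=\lfloor m/k\rfloor$ batches of $k$ blocks each. Apply $g$ to every batch. The result $x'\in\Omega$ is invariant under permutations of the batches.

Now let $S_s$ permute only the $j$-th sites of the batches. The stabilizer of $x'$ in this $S_s$ is normalized by the permutations of whole batches, so it is a normal subgroup. Its index is at most $d^{cn}$, which is less than $s!$ for large $n$. It therefore contains $\mathrm{Alt}(s)$. Since $\bigwedge^s\mathcal A=0$, it is all of $S_s$.

In particular, $x'$ is fixed by swapping the $j$-th sites of the first two batches. Undoing $g$ on the other batches shows that the coordinates of $F_{g,j}$ kill $x$, in the sense of §4.3 with $Y_0=\mathbb C$.

Consequently $L^{\otimes r'}$, applied to $r'$ of the $m$ blocks, annihilates $x$. This contradicts $L^{\otimes\ell}x\ne0$. Claim 3 and Theorem A follow. ∎

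## 5. The Lie algebra

In this section $\Gamma$ is not exceptional. Let $\mathfrak g_n\subset\mathcal A_n$ be the complexified Lie algebra of $G_n$. By Theorem A, some $\mathfrak g_n$ contains a non-scalar operator.

A *slice* of $X\in\mathcal A_{n+k}$ is an operator $(\mathrm{id}\otimes\varphi)X\in\mathcal A_n$, where $\varphi$ is a linear form on $\mathcal A_k$. For a vector state $\Psi$ we write the slice as $\langle\Psi|X|\Psi\rangle$.

**Proposition 5.** *For every $n$ there is a tensor product $\Psi\in V^{\otimes k}$ of members of $\Theta$ such that $X\mapsto\langle\Psi|X|\Psi\rangle$ maps $\mathfrak g_{n+k}$ onto $\mathcal A_n$.*

*Proof.* Let $\mathfrak h_n$ be the span of all slices of elements of $\mathfrak g_{n+k}$, for all $k\ge0$. It is $*$-closed and $G_n$-invariant. The family $(\mathfrak h_n)$ is closed under slicing and under tensoring with $1$.

Each $\mathfrak h_n$ is a Lie algebra. Indeed, if $X$ and $X'$ use disjoint ancilla sites, then
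$$[(\mathrm{id}\otimes\varphi)X,\ (\mathrm{id}\otimes\varphi')X']=(\mathrm{id}\otimes\varphi\otimes\varphi')[X,X']. \tag{6}$$

The closure properties give $\sum_j\mathfrak h_1^{(j)}\subset\mathfrak h_n\subset\mathfrak h_1^{\otimes n}$. So $\mathfrak h_n$ generates $\mathcal B^{\otimes n}$, where $\mathcal B\ne\mathbb C1$ is the algebra generated by $\mathfrak h_1$. Since (I) fails, $\mathcal B=\mathcal A$. Thus $\mathfrak h_1=\mathbb C1\oplus\bigoplus_i\mathfrak s_i$, with $*$-closed simple ideals $\mathfrak s_i$.

By Lemma 1, some $\mathfrak g_n$ contains an operator that is not 1-local. A suitable slice of it is an element of $\mathfrak h_2$ that is not 1-local. The $(\mathfrak h_1\oplus\mathfrak h_1)$-module $\mathfrak h_1\otimes\mathfrak h_1$ is semisimple and multiplicity-free. Hence its submodule $\mathfrak h_2$ contains $\mathfrak s_i\otimes\mathfrak s_j$ for some $i,j$.

Define
$$\mathcal C_n=\{a\in\mathcal A_n:\ a\otimes\mathfrak s_j\subset\mathfrak h_{n+1}\}.$$
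This space contains $1$, is $*$-closed and $G_n$-invariant, and lies in $\mathfrak h_n$ by slicing. The identities
$$[a\otimes1,\,a'\otimes b]=[a,a']\otimes b,\qquad[a\otimes b,\,a\otimes b']=a^2\otimes[b,b']$$
show that it is closed under commutators and squares. It is therefore an associative algebra.

The family $(\mathcal C_n)$ is also closed under slicing and under tensoring with $1$, so $\mathcal C_n=\mathcal C_1^{\otimes n}$. Since $\mathcal C_1\supset\mathfrak s_i$ and (I) fails, $\mathcal C_1=\mathcal A$. Hence $\mathfrak h_n=\mathcal A_n$.

Product states from $\Theta$ span the linear forms on each $\mathcal A_k$. Choose finitely many slices by such states that span $\mathcal A_n$, and place their ancillas side by side. ∎

The next proposition produces an operator that factors exactly between system and ancillas. It uses Razmyslov's device [19] of generating traces by acting on an alternating tensor. Put
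$$h=t-\tfrac1d\in\mathfrak{sl}_d\otimes\mathfrak{sl}_d.$$

**Proposition 6.** *There are $k$ and a nonzero Hermitian $Z\in\mathcal A_k$ with $h\otimes Z\in\mathfrak g_{2+k}$.*

*Proof.* Put $D=d^2$, and let $\omega\in\mathcal A_D$ span the line $\bigwedge^D\mathcal A$. Choose a state $\varphi_0$ on $k_0$ ancilla sites that satisfies Proposition 5 for both $n=1$ and $n=D+2$.

Let $\mathcal O$ be the ring of polynomial functions of $\varphi\in\mathcal A_{k_0}^*$. Let $\mathcal L_n\subset\mathcal O\otimes\mathcal A_n$ be the complex span of the maps
$$\varphi\mapsto(\mathrm{id}\otimes\varphi^{\otimes r})X,\qquad r\ge0,\quad X\in\mathfrak g_{n+rk_0}.$$
This space is graded by $r$ and is $S_n$-invariant. It is a Lie algebra by (6), and it contains a copy of $\mathcal L_1$ at each site.

Choose $x_1,\dots,x_{D-1}\in[\mathcal L_1,\mathcal L_1]$ whose values at $\varphi_0$ form a basis of $\mathfrak{sl}_d$. Put
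$$\kappa_{ij}=\operatorname{tr}(\operatorname{ad}x_i\operatorname{ad}x_j)\in\mathcal O,\qquad\Delta=\det\kappa.$$
Then $\Delta(\varphi_0)\ne0$. Define
$$\mathcal M=\{Y\in\mathcal O\otimes\mathcal A_2:\ Y\otimes\omega\in\mathcal L_{D+2}\}.$$

The space $\mathcal M$ is stable under $\operatorname{ad}x_i$ at either of its two sites. It is also stable under multiplication by $\kappa_{ij}$. To see this, apply $\operatorname{ad}x_i\operatorname{ad}x_j$ at each of the $D$ sites of $\omega$ and add the results. An endomorphism acts in this way on the top exterior power by its trace.

In any representation $\rho$ of $\mathfrak{sl}_d$, the Casimir operator $C_\rho$ of the Killing form satisfies
$$\Delta\,C_\rho=\sum_{i,j}\operatorname{adj}(\kappa)_{ij}\,\rho(x_i)\rho(x_j),$$
where $\operatorname{adj}$ denotes the adjugate. This holds wherever $\Delta\ne0$, and hence identically. So $\mathcal M$ is stable under $\Delta$, $\Delta C_1$ and $\Delta C_{12}$. Here $C_1$ and $C_{12}$ are the Casimir operators on $\mathcal A_2$ for the adjoint action at site 1 and for the diagonal adjoint action.

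The projection onto $\ker C_{12}=\operatorname{span}(1,h)$ is a polynomial $f(C_{12})$. Since $C_11=0$ and $C_1h=h$, the operator $\Pi=C_1f(C_{12})$ is a projection onto $\mathbb Ch$. For some $e$ we have $\Delta^e\Pi\mathcal M\subset\mathcal M$.

Take an element of $\mathcal L_{D+2}$ with value $h\otimes\omega$ at $\varphi_0$, and antisymmetrize its last $D$ sites. This gives $Y\in\mathcal M$ with $Y(\varphi_0)=h$. Then $\Delta^e\Pi Y=p\,h$ for a nonzero polynomial $p$.

Let $p_r$ be a nonzero homogeneous component of $p$. There is $X\in\mathfrak g_{D+2+rk_0}$ with
$$(\mathrm{id}\otimes\varphi^{\otimes r})X=p_r(\varphi)\,h\otimes\omega\qquad\text{for all }\varphi.$$
Symmetrize $X$ over its $r$ ancilla blocks. A symmetric tensor is determined by its polynomial, so the result is $h\otimes Z$ with $Z\ne0$. Finally, since the Lie algebra is $*$-closed, we may replace $Z$ by a nonzero one of $Z+Z^*$ and $i(Z-Z^*)$. ∎

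We also need the standard estimate for repeated weak interactions, as in [16].

**Lemma 7.** *Let $X\in\mathfrak g_{n+k}$ be anti-Hermitian, let $\Psi\in V^{\otimes k}$ be a unit vector, and put $X_0=\langle\Psi|X|\Psi\rangle$. Let $g\in G$ be the product of $M$ copies of $e^{X/M}$, each acting on the $n$ system sites and its own ancilla block. Then for unit vectors $\xi$,*
$$\|g(\xi\otimes\Psi^{\otimes M})-e^{X_0}\xi\otimes\Psi^{\otimes M}\|=O(M^{-1/2}),$$
*uniformly for bounded $\|X\|$.*

*Proof.* We have
$$\langle\Psi^{\otimes M}|g|\Psi^{\otimes M}\rangle=\big(1+X_0/M+O(M^{-2})\big)^M=e^{X_0}+O(M^{-1}).$$
So the two unit vectors have inner product $1+O(M^{-1})$. ∎

## 6. Proofs of Theorems B and C

### 6.1 Proof of Theorem B

**(a) ⇒ (c) ⇒ (b).** Write the target unitary as $e^{X_0}$ with $X_0$ anti-Hermitian. Lift $X_0$ by Proposition 5, take the anti-Hermitian part of the lift, and apply Lemma 7. This gives (c), which contains (b).

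**(a) ⇒ (d).** In Proposition 6, let $\Psi$ be a unit eigenvector of $Z$ with eigenvalue $\zeta\ne0$. Up to a phase, $\exp(i\theta\,h\otimes Z/\zeta)$ is the required element.

**(b) or (d) ⇒ (a).** Suppose that $\Gamma$ is exceptional. Define $\mathcal X_n\subset\mathcal A_n$ to be

* $\mathcal B^{\otimes n}$ in case (I),
* the union of the $mn$ factor algebras in case (II),
* the set of scalar multiples of Pauli operators in case (III).

In each case $\mathcal X_n$ is a $G_n$-invariant finite union of subspaces, and slices of elements of $\mathcal X_{n+k}$ lie in $\mathcal X_n$. If (1) holds and $x\in\mathcal X_n$, then
$$\|\langle\Psi|g^*(x\otimes1)g|\Psi\rangle-u^*xu\|\le2\varepsilon\|x\|.$$
So every unitary implemented with ancillas preserves $\mathcal X_n$.

Under (b) or (d), the connected group $\{e^{i\theta t}\}$ therefore preserves each maximal subspace of $\mathcal X_2$. Hence so does $\operatorname{ad}t$. In terms of matrix units,
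$$[t,b\otimes1]=\sum_{i,j}[E_{ij},b]\otimes E_{ji}.$$

In case (I), this gives $[\mathcal A,\mathcal B]\subset\mathcal B$, which forces $\mathcal B=\mathbb C1$ or $\mathcal B=\mathcal A$. In cases (II) and (III), it gives $[t,b\otimes1]\in\mathcal A\otimes1$ for some non-scalar $b$. Then $b$ commutes with all traceless matrices. Each conclusion is a contradiction.

**Encoded universality.** Kempe, Bacon, Lidar and Whaley [11] proved that, on the $\mathrm{SU}(2)$-invariant subspace of an even number of qubits, the exchange gates $e^{i\theta t_{ij}}$ generate a group containing the special unitary group of that subspace.

Let $C_0\subset(\mathbb C^2)^{\otimes4}\subset V^{\otimes4}$ be the two-dimensional invariant subspace. Then $C_0^{\otimes n}$ lies in the invariant subspace of $4n$ qubits. So (d) makes $\Gamma$ encoded universal, with $C=C_0\otimes\Psi$.

Conversely, let $d=2$ and let $\Gamma$ be exceptional. Then each $\mathfrak g_n$ is abelian or lies in $\mathbb C\oplus\mathfrak{sl}_2^{\oplus n}$. It has no subquotient $\mathfrak{sl}_4$, so $\Gamma$ cannot realize all unitaries on two encoded qubits. ∎

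### 6.2 Proof of Theorem C

**An interaction obtained from basis ancillas.** The algebra $\mathfrak g_{2+k}$ is the Lie algebra of the Zariski closure of a group generated by scalars and algebraic matrices. It is therefore defined over $\overline{\mathbb Q}$, and we may take $Z$ in Proposition 6 to have algebraic entries.

On $N=3+k$ sites, put
$$X=[h_{13}\otimes Z,\ h_{23}\otimes Z]=[t_{13},t_{23}]\otimes Z^2.$$
This element lies in the real Lie algebra of the compact connected semisimple group $S=[G_N^\circ,G_N^\circ]$.

Choose a computational-basis state $|v\rangle$ with $\langle v|Z^2|v\rangle>0$. Slice $X$ with $|0\rangle$ at site 3 and $|v\rangle$ on the last $k$ sites. The result is a positive multiple of
$$K=\sum_{a}\big(|a0\rangle\langle0a|-|0a\rangle\langle a0|\big).$$
By Lemma 7, we obtain $e^{\theta K}$ within error $\eta$, for $|\theta|\le2\pi$, using $O(\eta^{-2})$ elements of $S$ and only basis ancillas.

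**Simulation using $K$.** Use only the levels $0$ and $1$, and encode the bit $b$ as $|b,1-b\rangle$. On an encoded qubit, $e^{\theta K}$ is the real rotation $R(\theta)$.

On the same two levels, $t\,e^{\pi K/2}$ multiplies $|10\rangle$ by $-1$ and fixes the other three basis states. Applied to the first site of one encoded qubit and the second site of another, it is the encoded controlled-$Z$ gate $CZ$.

The product $R(\theta/2)\,CZ\,R(-\theta/2)\,CZ$, with the rotations on the target, is a controlled rotation. Adding one qubit to record real and imaginary parts turns a phase gate into a controlled rotation and preserves measurement statistics [20]. So these gates simulate Clifford+$T$ circuits with constant overhead.

**Compilation into $\Gamma$.** Allow inverse gates for the moment. Up to phases, the circuits lying in $G_N^\circ$ are dense in it, because it is open in $G_N$. Their commutators therefore generate a dense subgroup of $S$. By Kuranishi's theorem [14], the pairs that generate a dense subgroup of a connected semisimple Lie group include a nonempty open set. So two fixed circuits generate a dense subgroup of $S$.

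We use the Solovay–Kitaev theorem in the following form [13, Theorem 2.4 and the remark after its proof]. In a compact connected semisimple matrix group, any efficiently computable element can be approximated within $\eta$, in time polylogarithmic in $1/\eta$, by a word in a fixed finite, inverse-closed, densely generating set of algebraic matrices. This compiles the required elements of $S$.

To remove inverses, apply Dirichlet's approximation theorem to the eigenvalues of each gate $\gamma$. It gives a positive integer $j\le\eta^{-O(1)}$ with $\|\gamma^{j-1}-\gamma^{-1}\|\le\eta$, and such a $j$ can be found by search. Wire permutations are absorbed by relabelling.

Errors add, so inverse-polynomial accuracy at each stage gives total error at most $\varepsilon$ in polynomial time. ∎
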